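\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diverg}{div}

\begin{document}

\title{Three-dimensional MHD with spatially constant noise: interaction estimates and global regularity up to the critical Hurst index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional incompressible MHD equations are considered in an imposed magnetic field which is constant in space and is the time derivative of a fractional Brownian motion of Hurst index $H$. This is a linear transport noise which leaves the energy balance unchanged. We prove that it prevents blow-up with probability one for every $H<2/5$, every nonzero intensity and all smooth data and forces, as soon as either the viscosity or the resistivity is positive. This is the whole range in which the energy is subcritical with respect to the noise. The proof rests on a probabilistic interaction estimate for the two Els\"asser fields, each of which is a random drift for the other. For Brownian noise, which is supercritical, and equal viscosity and resistivity, we show that Type I blow-up has probability zero.
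\end{abstract}

\section{Introduction}

Let $D$ be $\R^3$ or the torus $\mathbb{T}^3$, let $W$ be a fractional Brownian motion in $\R^3$ with Hurst index $H\in(0,1/2]$, and let $\sigma\in\R$ and $\nu,\eta\ge0$. We study one problem, written in three ways.
\begin{enumerate}
\item The stochastic MHD system for a divergence-free velocity $u$ and magnetic field $h$:
\begin{equation}\tag{sMHD}\label{sMHD}
\begin{aligned}
du+(u\cdot\nabla u-h\cdot\nabla h+\nabla p-\nu\Delta u-f)\,dt&=\sigma\nabla h\circ dW,\\
dh+(u\cdot\nabla h-h\cdot\nabla u-\eta\Delta h)\,dt&=\sigma\nabla u\circ dW .
\end{aligned}
\end{equation}
It describes a conducting fluid whose total magnetic field is $h+\sigma\dot W$.
\item The system for the Els\"asser fields $z^\pm=u\pm h$, with $\nu_0=(\nu+\eta)/2$ and $\nu_1=(\nu-\eta)/2$:
\begin{equation}\tag{sE}\label{sE}
dz^\pm+(z^\mp\cdot\nabla z^\pm+\nabla p-\nu_0\Delta z^\pm-\nu_1\Delta z^\mp-f)\,dt=\pm\sigma\nabla z^\pm\circ dW .
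\end{equation}
\item The random PDE for $v^\pm=\tau_{\pm\sigma W_t}z^\pm$, where $\tau_ya=a(\cdot-y)$:
\begin{equation}\tag{rE}\label{rE}
\partial_tv^\pm+\Pi\big(\tau_{\pm B_t}v^\mp\cdot\nabla v^\pm\big)=\nu_0\Delta v^\pm+\nu_1\Delta\tau_{\pm B_t}v^\mp+f^\pm .
\end{equation}
Here $B=2\sigma W$, $\Pi$ is the Leray projection and $f^\pm=\tau_{\pm\sigma W_t}\Pi f$.
\end{enumerate}
The three are equivalent when $W$ is smooth. The last one makes sense for every continuous path, and we take it as the definition of the problem. For $H=1/2$ it gives the Stratonovich solution. Smooth data have a unique smooth solution up to a maximal time $T^*$, and the question is whether $T^*=\infty$.

\subsection{Deterministic case $\sigma=0$}

Since $h\equiv0$ is then allowed, the system contains the Navier--Stokes and Euler equations. Recent preprints construct finite-time singularities for both: for Navier--Stokes with a smooth compactly supported force \cite{OAI,LR}, and for Euler with smooth periodic data \cite{ABC}. We do not use these results. They indicate that there is blow-up to be prevented.

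A constant imposed field moves $z^+$ and $z^-$ in opposite directions. On $\R^3$ this gives global solutions for data which are small compared with the field \cite{BSS,HXY}.

\subsection{Stochastic case $\sigma\neq0$}

Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} proved that the Brownian noise $\sigma\nabla u\circ dW$ preserves Sobolev regularity in a linear transport equation whose drift satisfies the Ladyzhenskaya--Prodi--Serrin condition. Their drift is deterministic. They point to random drifts, and through them to nonlinear equations, as a main open direction. The obstacle was already noted in \cite{FGP}: for a single fluid, a spatially constant noise disappears after a translation.

Later work on three-dimensional fluids has therefore used other noises. Transport noise which oscillates rapidly in space gives global regularity with high probability; see \cite{FL} for the vorticity equation, \cite{Luo} for MHD and \cite{Agr} for the Navier--Stokes equations in velocity form. There the noise is chosen according to the size of the data and the desired probability. Probability one can be reached with superlinear It\^o noise \cite{BMX}, which alters the energy balance.

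In \eqref{sE} each field solves, up to pressure and dissipation, a transport equation as in \cite{BFGM}, with the other field as its drift. The noise has opposite signs in the two equations, so no translation removes it. The mechanism is related to modulated dispersion \cite{DT,ChG}, except that the oscillating phase involves only the frequency of the drift.

\subsection{Aim of this paper}

We show that spatially constant noise suffices to prevent blow-up for this system. The smoothness required of the data is stated in Condition~\ref{cond}.

\begin{theorem}\label{main}
Let $H<2/5$, $\sigma\ne0$ and $\nu+\eta>0$. For all smooth data $u_0,h_0$ and every smooth force $f$, the solution of \eqref{sMHD} is smooth for all times with probability one.
\end{theorem}

Nothing is assumed to be small or large, and the noise does not depend on the data. The non-resistive case $\eta=0$ and the inviscid case $\nu=0$ are both included. The noise does no work: every path satisfies
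\[
\tfrac12\tfrac{d}{dt}\big(\|u\|_{L^2}^2+\|h\|_{L^2}^2\big)+\nu\|\nabla u\|_{L^2}^2+\eta\|\nabla h\|_{L^2}^2=\langle f,u\rangle .
\]
For the Brownian noise of \cite{BFGM} we obtain less.

\begin{theorem}\label{typeI}
Let $H=1/2$, $\sigma\neq0$ and $\nu=\eta>0$. For all smooth data and forces, almost surely on $\{T^*<\infty\}$,
\[
\limsup_{t\uparrow T^*}\sqrt{T^*-t}\,\big(\|u(t)\|_{L^\infty}+\|h(t)\|_{L^\infty}\big)=\infty .
\]
\end{theorem}

To our knowledge, the corresponding deterministic statement is open for the Navier--Stokes equations without symmetry; see \cite{KNSS} for the axisymmetric case.

\subsection{Criticality}

The change of scale $v\mapsto\lambda^{3/2}v(\lambda^{5/2}t,\lambda x)$ preserves the energy and the nonlinear term. It multiplies $\nu$ and $\eta$ by $\lambda^{1/2}$ and, in law, $\sigma$ by $\lambda^{5H/2-1}$. As $\lambda\to0$ the dissipation becomes negligible, while the noise becomes dominant exactly when $H<2/5$. Thus $H=2/5$ plays the role of Lions' exponent $5/4$ for hyperviscosity \cite{Lio}, with $1/(2H)$ in place of the power of the Laplacian.

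The same number appears for ordinary differential equations. With fractional noise and a deterministic drift in $L^p(\R^d)$, the subcritical range is $d/p<1/H-1$ \cite{BLMy,BLMa}. For $d=3$ and $p=2$ this reads $H<2/5$.

\subsection{Concluding remarks and generalizations}

Theorem~\ref{main} is not a statement about the Navier--Stokes equations, because the noise generates a magnetic field even when $h_0=0$. Its null set may depend on the data. The proof does not cover the endpoint $H=2/5$ or the ideal case $\nu=\eta=0$. We do not prove that blow-up occurs for $H>2/5$, so the range is optimal only in the sense of scaling. Theorem~\ref{typeI} restricts the rate of a singularity but does not exclude one.

\section{Regularity for sMHD}\label{sec:reg}

\subsection{Assumptions}

\begin{condition}\label{cond}
The fields $u_0,h_0$ are divergence-free and belong to $H^k(D)$, and $f\in C([0,\infty);H^k(D))$, for every $k$. All three are deterministic.
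\end{condition}

We write $v=(v^+,v^-)$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(D)$. The letters $N,J,\lambda,\Lambda$ denote dyadic integers. The smooth radial Fourier multiplier $P_{\le\lambda}$ equals $1$ on $|\xi|\le\lambda$ and $0$ on $|\xi|\ge2\lambda$, and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. The centred Gaussian density with covariance $\ell^2\mathrm{Id}$ is $g_\ell$. On the torus, functions are regarded as periodic and Fourier integrals become sums. Since $\ell$ will stay bounded, the estimates for convolution with $g_\ell$ are the same in both cases.

Only the law of $W$ matters. We may therefore use the Mandelbrot--Van Ness representation by a two-sided Brownian motion $\beta$, with its usual filtration $(\F_t)$. For $0\le s<t$,
\begin{equation}\label{MvN}
B_t=m_{s,t}+c_{H,\sigma}\int_s^t(t-r)^{H-1/2}d\beta_r ,
\end{equation}
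where $m_{s,t}$ is $\F_s$-measurable. Hence, for an $\F_s$-measurable function $a$,
\begin{equation}\label{smooth}
E[\tau_{B_t}a\mid\F_s]=g_{\ell(t-s)}*\tau_{m_{s,t}}a,\qquad \ell(r)=c\,r^H,\quad c>0 .
\end{equation}

In the rest of Section~\ref{sec:reg} we assume the hypotheses of Theorem~\ref{main}. We fix $T>0$ and a number $\gamma$ with $\max(H,1/3)<\gamma<2/5$, and we set
\[
\theta=\frac1\gamma-\frac52\in\Big(0,\frac12\Big),\qquad \delta_\lambda=\lambda^{-1/\gamma}=\lambda^{-5/2-\theta}.
\]
Then $\ell(r)^{-1}\le Cr^{-\gamma}$ for $r\le T$. Moreover $\lambda\ell(\delta_\lambda)$ is a constant times a positive power of $\lambda$. So, in time $\delta_\lambda$, the noise averages out frequency $\lambda$ up to an error smaller than any power of $\lambda^{-1}$.

\subsection{Strategy of proof}

The nonlinear terms are controlled by the interaction
\[
I(t)=\int_D|v^+(t)|^2\,|\tau_{B_t}v^-(t)|^2dx=\int_D|z^+|^2|z^-|^2dx .
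\]
First, we bound $E\int_0^TI\,dt$. If the fields were independent of the noise, this would follow from \eqref{smooth}. They are not, but their energy densities move with fluxes of size $I^{1/2}$ in $L^1$. This leads to a linear Volterra inequality whose kernel is integrable when $H<2/5$. The functional we use is a probabilistic relative of the interaction functionals of \cite{Gli,CKSTT}. For a constant imposed field, a deterministic bilinear estimate is used in \cite{JRZ}.

Second, we estimate the flux of energy into frequency $N$. Low frequencies of the drift are treated by a commutator. At high frequencies we freeze the fields a short time earlier and obtain a martingale, as in stochastic sewing \cite{Le}. The error is controlled by $I$.

The second step gains a fixed fraction of a derivative. This improves the bound on $I$ over short intervals, and finitely many repetitions take us above $H^{1/2}$.

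\subsection{Preparation}

\begin{lemma}\label{local}
For every continuous path $B$, equation \eqref{rE} has a unique maximal solution, which lies in $C^1([0,T^*);H^k)$ for all $k$. If $T^*<\infty$, then $\|v(t)\|_{H^3}\to\infty$ as $t\uparrow T^*$. The solution is adapted, and $\|v(t)\|\le\|v(0)\|+2\int_0^t\|f\|\,dr$.
\end{lemma}

\begin{proof}
Translations are isometries which commute with derivatives. Since $|\nu_1|\le\nu_0$, the linear part is nonpositive in every $H^k$. The energy method for the Euler equations \cite[Chapter~3]{MB} therefore applies unchanged. The $L^2$ estimate for differences gives uniqueness and continuous dependence on the path, hence adaptedness.
\end{proof}

We next show that one dissipation acts on both fields. Define
\[
\Gamma(t)=\sup_{\xi\in\R^3}\ \sup_{0\le s<s'\le t}\ \frac{|\xi|^{5/4}}{(s'-s)^{1/2}}\Big|\int_s^{s'}e^{i\xi\cdot B_r}dr\Big| .
\]
This process is adapted, nondecreasing and left-continuous. Catellier and Gubinelli \cite[Theorem~1.4]{CG} proved that, for any exponent smaller than $1/(2H)$ in place of $5/4$, such a supremum is almost surely finite. Hence $\Gamma(T)<\infty$ almost surely.

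\begin{lemma}\label{linear}
Let $U(t,s)$ be the propagator of the linear part of \eqref{rE}. If $s\le t\le T$ and $\Gamma(t)\le A$, its symbol satisfies $|U_\xi(t,s)|\le Ce^{-c|\xi|^2(t-s)}$, with $C,c>0$ depending only on $A,T,\nu_0$.
\end{lemma}

\begin{proof}
Always $|U_\xi|\le1$, so we need only consider large $|\xi|$. On an interval $[s,s+|\xi|^{-2}]$, the vector $y(r)=e^{\nu_0|\xi|^2(r-s)}\hat v(r,\xi)$ solves $y'=G'y$, where
\[
G(r)=-\nu_1|\xi|^2\int_s^r\begin{pmatrix}0&e^{-i\xi\cdot B_{r'}}\\ e^{i\xi\cdot B_{r'}}&0\end{pmatrix}dr' .
\]
We have $|G'|\le\nu_0|\xi|^2$ and $|G|\le\nu_0A|\xi|^{-1/4}$. Integration by parts gives
\[
|y(r)-y(s)|=\Big|G(r)y(r)-\int_s^rGG'y\,dr'\Big|\le C|\xi|^{-1/4}|y(s)| .
\]
For large $|\xi|$, the propagator thus contracts by a factor $e^{-\nu_0/2}$ on each such interval.
\end{proof}

\begin{corollary}\label{parabolic}
\textup{(i)} If $s<t<T^*$, $t\le T$, $\Gamma(t)\le A$ and $\alpha\in[0,1]$, then
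\begin{equation}\label{maxreg}
\int_s^t\|\nabla v\|^2dr\le C(t-s)^\alpha\|v(s)\|_{H^\alpha}^2+C\int_s^t(1+I)\,dr .
\end{equation}
\textup{(ii)} If $\Gamma(T)<\infty$ and $\sup_{t<T\wedge T^*}\|v(t)\|_{H^\alpha}<\infty$ for some $\alpha>1/2$, then $T^*>T$.
\end{corollary}

\begin{proof}
The nonlinear terms have the form $\Pi\diverg F$ with $\|F\|^2\le CI$. For (i), apply Young's convolution inequality to Duhamel's formula at each frequency, and use $\int_0^L|\xi|^2e^{-2c|\xi|^2r}dr\le C(L|\xi|^2)^\alpha$.

For (ii), Lemma~\ref{linear} and Duhamel's formula show that a bound on $F$ in $H^b$ gives a bound on $v$ in $H^{b'}$ for all $b'<b+1$. We may take $b=2\alpha-3/2$ if $\alpha<3/2$, and $b=\alpha$ if $\alpha>3/2$. Finitely many steps give a bound in $H^3$.
\end{proof}

\subsection{Main result on a priori estimates}

Fix $\alpha\in[0,1/2]$ and $A,R>\|v(0)\|_{H^3}$, and consider the stopping time
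\[
\zeta=T\wedge\inf\{t:\ \Gamma(t)>A\ \text{ or }\ \|v(t)\|_{H^\alpha}>A\ \text{ or }\ \|v(t)\|_{H^3}>R\}<T^* .
\]

\begin{theorem}\label{apriori}
Let $\varepsilon=\min(\theta,1/56)$. For all $N\ge2$,
\[
E\sup_{t\le\zeta}\|P_Nv(t)\|^2\le CN^{-2\alpha-\varepsilon},
\]
where $C$ does not depend on $N$ or $R$.
\end{theorem}

Until the end of its proof, $v(t)$ stands for $v((t\wedge\zeta)\vee0)$. The path $B$ is not stopped. Constants may depend on $A,T,\alpha$, the data and the parameters of the equation, but not on $R$. The only role of $R$ is to make all quantities bounded. We put $e^\pm=|v^\pm|^2$ and, for $r\le t$ and $y\in\R^3$,
\[
I_y(r,t)=\langle e^+(r),\tau_{B_t+y}e^-(r)\rangle,\qquad I(t)=I_0(t,t),\qquad K(t)=1+I(t)+\one_{\{t<\zeta\}}\|\nabla v(t)\|^2 ,
\]
with $K=1$ for negative times. By the equation,
\begin{equation}\label{timeder}
\|\partial_tv\|_{H^{-1}}^2+\one_{\{0<t<\zeta\}}\|v\|_{H^1}^2\le CK .
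\end{equation}

\subsection{The interaction estimate}

\begin{proposition}\label{interaction}
Let $X(t)$ be $K(t)$ or $I_y(t-\rho,t)$, with $y\in\R^3$ and $\rho\ge0$. Then $E\int_0^TX\,dt\le C$. If $\alpha>1/8$, then also
\[
E\Big[\int_s^tX\,dr\Bigm|\F_s\Big]\le C(t-s)^{\kappa'}\qquad(0\le s<t\le T),
\]
where $\kappa'=\min\{\frac85(\alpha-\frac18),\frac45\alpha\}>\alpha-\frac18$. The constants do not depend on $y$ or $\rho$.
\end{proposition}

\begin{proof}
Fix $s<t$ and an event of positive probability in $\F_s$. Let $E'$ be the expectation conditioned on it, and set
\[
Q(r)=\sup_yE'I_y(r,t),\qquad r\le t .
\]

\emph{Step 1: Times $r\le s$.} By \eqref{smooth}, Young's inequality and the embedding $H^\alpha\subset L^{6/(3-2\alpha)}$,
\begin{equation}\label{frozen}
Q(r)\le C\ell(t-s)^{-(3-4\alpha)}\le C(t-s)^{-\gamma(3-4\alpha)} .
\end{equation}
If $s=0$, we have instead $Q(r)\le\|v(0)\|_{L^4}^4$.

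\emph{Step 2: Transport of the energy densities.} Let $s<r<t$, $L=t-r$ and $\ell=\ell(L)$. We estimate $E'\partial_rI_y(r,t)$ from above. It is enough to treat the derivative of $e^+$. The other term is the same with $(v^+,v^-,B,y)$ replaced by $(v^-,v^+,-B,-y)$.

The derivative vanishes for $r>\zeta$. For $r<\zeta$,
\begin{equation}\label{localenergy}
\partial_re^+\le\nu_0\Delta e^+-\diverg\big(e^+\tau_{B_r}v^-+2\pi v^+\big)+2f^+\cdot v^++2\nu_1v^+\cdot\Delta\tau_{B_r}v^- .
\end{equation}
The pressure $\pi$ satisfies $\|\pi\|\le I^{1/2}$. So the flux is bounded pointwise by $|v^+|$ times a function of $L^2$ norm at most $3I^{1/2}$.

Conditioning on $\F_r$ replaces the test function $\tau_{B_t+y}e^-$ by $\psi_0=g_\ell*\tau_{m_{r,t}+y}e^-\ge0$. Put $\psi=g_\ell*\psi_0$ and $Z=\langle e^+,\psi\rangle$. Then
\[
|\nabla^k\psi_0|\le C\ell^{-k}\psi\quad(k\le2),\qquad\|\psi\|_{L^1}\le C,\qquad\|v^+\psi\|\le\|\psi\|_{L^\infty}^{1/2}Z^{1/2}\le C\ell^{-3/2}Z^{1/2}.
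\]
Also $E'Z=\int g_\ell(y')E'I_{y+y'}(r,t)\,dy'\le Q(r)$.

Let $\Lambda\ge1$ be the smallest dyadic integer with $\delta_{2\Lambda}<L$, so that $\Lambda\le CL^{-\gamma}$. We test against $\psi_0$ the first three terms of \eqref{localenergy}, and the last one with $P_{\le\Lambda}v^-$ in place of $v^-$. The result is at most
\begin{equation}\label{mainterms}
C\big(\ell^{-2}Z+\ell^{-5/2}I^{1/2}Z^{1/2}+Z^{1/2}+\Lambda\ell^{-3/2}K^{1/2}Z^{1/2}\big)\le CL^{-5\gamma/2}(K+Z).
\end{equation}

\emph{Step 3: High frequencies in the last term of \eqref{localenergy}.} This step is not needed when $\nu=\eta$. For $\lambda>\Lambda$, hence $\delta_\lambda<L$, and for $r'\le r$, put
\[
Y(r')=\big\langle v^+(r')\cdot\Delta P_\lambda\tau_{B_r}v^-(r'),\ \tau_{B_t+y}e^-(r')\big\rangle,\qquad r_*=s\vee(r-\delta_\lambda).
\]
We have to estimate the expectation of
\begin{equation}\label{three}
\one_{\{r<\zeta\}}Y(r)=\one_{\{r_*<\zeta\}}\big(Y(r)-Y(r_*)\big)-\one_{\{r_*<\zeta\le r\}}Y(r)+\one_{\{r_*<\zeta\}}Y(r_*).
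\end{equation}

Let $\phi$ be a translate of $g_\ell$ or of $g_\ell*e^-$. Then $\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^3}\le C\ell^{-3}$. By Sobolev's inequality, duality and interpolation, multiplication by $\phi$ has norm at most $C\ell^{-3}$ on $H^b$ for $|b|\le1$. In particular, \eqref{timeder} gives
\[
\|g_\ell*\partial_{r'}e^-\|_{L^\infty}\le C\ell^{-3}\|v^-\|_{H^1}\|\partial_{r'}v^-\|_{H^{-1}}\le C\ell^{-3}K(r').
\]
Using $b=\alpha$ for $Y$, and $b=\pm1$ for the derivatives of its first two factors, we get
\begin{equation}\label{Ybounds}
|E[Y(r')\mid\F_r]|\le CL^{-3\gamma}\lambda^{2-2\alpha},\qquad|E[\partial_{r'}Y(r')\mid\F_r]|\le CL^{-3\gamma}\lambda^2K(r').
\end{equation}

We now sum \eqref{three} over $\lambda$ and integrate in $r\in(s,t)$. Note that $t-r'\le2L$ for $r'\in[r-\delta_\lambda,r]$, and that
\[
\sum_{\delta_\lambda<L'}\delta_\lambda\lambda^{2-2\alpha}\le C(L')^{1-\gamma(2-2\alpha)},
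\]
also with $0$ in place of $\alpha$. By the second bound in \eqref{Ybounds}, the first term of \eqref{three} contributes at most $C\int_s^t(t-r')^{1-5\gamma}E'K(r')\,dr'$. Here $5\gamma-1<5\gamma/2$.

The second term of \eqref{three} occurs only for $s<\zeta\le r<\zeta+\delta_\lambda$. The third term with $r_*=s$ occurs only for $r\le s+\delta_\lambda$. By the first bound in \eqref{Ybounds}, these two contribute at most $CE'\mathcal R(t)$, where
\[
\mathcal R(t)=(t-s)^{1-\gamma(5-2\alpha)}+\one_{\{s<\zeta<t\}}(t-\zeta)^{1-\gamma(5-2\alpha)} .
\]

There remains the third term with $r_*=r-\delta_\lambda$. By \eqref{MvN}, the variable $\xi\cdot B_r+\xi'\cdot B_t$ is Gaussian given $\F_{r_*}$. Its conditional variance is
\begin{multline*}
c_{H,\sigma}^2\int_{r_*}^r\big|\xi(r-r')^{H-1/2}+\xi'(t-r')^{H-1/2}\big|^2dr'+|\xi'|^2\ell^2\\
\ge\tfrac14|\xi|^2\ell(\delta_\lambda)^2+\tfrac23|\xi'|^2\ell^2 .
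\end{multline*}
We used $|a+b|^2\ge\frac14|a|^2-\frac13|b|^2$, $H\le1/2$ and $\ell(\delta_\lambda)\le\ell$. Expand $e^-(r_*)$ in Fourier modes $\xi'$, whose coefficients are bounded by the energy. Since $\ell^{-1}\le C\lambda$, we obtain
\[
|E[Y(r_*)\mid\F_{r_*}]|\le C\lambda^2\ell^{-3}e^{-c\lambda^2\ell(\delta_\lambda)^2}\le C\lambda^{-1}.
\]
This is summable in $\lambda$, and its contribution is absorbed by the term with $K\ge1$.

\emph{Step 4: Conclusion.} We integrate in $r$, take the supremum in $y$ and apply Gronwall's lemma to $Q$. The kernel in \eqref{mainterms} is integrable because $5\gamma/2<1$. We find
\begin{equation}\label{volterra}
\sup_{r\le t}Q(r)\le C\sup_{r\le s}Q(r)+CE'\mathcal R(t)+C\int_s^t(t-r)^{-5\gamma/2}E'K(r)\,dr .
\end{equation}
The left side dominates $E'I(t)$ and $E'I_y(t-\rho,t)$.

Now let $t$ vary and put $\bar K(t)=E'\int_s^tK\,dr$. Integrating \eqref{volterra} in $t$ and using \eqref{maxreg} on $[s\wedge\zeta,t\wedge\zeta]$, we get
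\[
\bar K(t)\le CS(t)+C\int_s^t(t-r)^{-5\gamma/2}\bar K(r)\,dr .
\]
If $s=0$ we can take $S=1$. If $\alpha>1/8$ we can take $S(t)=(t-s)^{\kappa'}$, by \eqref{frozen} and the inequalities
\[
1-\gamma(3-4\alpha)>\tfrac85\big(\alpha-\tfrac18\big),\qquad2-\gamma(5-2\alpha)>\tfrac45\alpha .
\]
The singular Gronwall lemma \cite[Lemma~7.1.1]{Hen} gives $\bar K\le CS$. Inserting this in the integral of \eqref{volterra} gives the same bound for $I_y(t-\rho,t)$. The conditioning event was arbitrary, so the proof is complete.
\end{proof}

\subsection{Estimates for the energy flux}

Fix $N\ge2$. Divide $[0,T]$ into the intervals $S_i=[t_{i-1},t_i]$, where $t_i=\min(iN^{-2},T)$. For an integer $q\ge1$ and a process $X$, set
\[
\tn{X}=\Big(\sum_iE\Big(\int_{S_i}|X|\,dt\Big)^q\Big)^{1/q},\qquad\N(X)=E\max_i\sup_{t\in S_i}\Big|\int_{t_{i-1}}^tX\,dr\Big| .
\]
Both are seminorms. By the Cauchy--Schwarz and Jensen inequalities,
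\begin{equation}\label{Nbounds}
\N(X)\le\tn{X},\qquad\N(X)\le N^{-1}\tn{X^2}^{1/2}.
\end{equation}

\begin{lemma}\label{windows}
Let $\kappa=\max(\alpha-\frac18,0)$. One can choose $q$, depending only on $\alpha$, so that
\[
\tn{K(\cdot-\rho)}+\tn{I_y(\cdot-\rho,\cdot)}\le CN^{-2\kappa}\qquad\text{for all }y\in\R^3,\ 0\le\rho\le N^{-2}.
\]
\end{lemma}

\begin{proof}
If $\alpha\le1/8$, take $q=1$ and use Proposition~\ref{interaction}. Otherwise let $X$ be one of the processes in that proposition. Write $(\int_{S_i}X)^q$ as an integral over ordered times and condition successively, as in Khasminskii's lemma. This gives $E(\int_{S_i}X)^q\le q!\,(CN^{-2\kappa'})^q$. Hence $\tn{X}\le CN^{2/q-2\kappa'}$, which suffices for large $q$. For $K(\cdot-\rho)$, note that a shifted interval is covered by two adjacent ones.
\end{proof}

We fix this $q$ from now on.

\begin{lemma}\label{martingale}
Let $X$ be bounded and progressively measurable, with $E[X(t)\mid\F_{t-\delta}]=0$ for all $t$. Then $\N(X)\le C\delta^{1/2}\tn{X^2}^{1/2}$.
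\end{lemma}

\begin{proof}
Cut $S_i$ into consecutive blocks of length $\delta$, the last one possibly shorter. The integrals of $X$ over the even blocks are martingale differences, and so are those over the odd blocks. The square of the integral over any part of a block is at most $\delta$ times the integral of $X^2$ over that block. The Burkholder--Davis--Gundy inequality gives
\[
E\sup_{t\in S_i}\Big|\int_{t_{i-1}}^tX\,dr\Big|^{2q}\le C\,E\Big(\delta\int_{S_i}X^2dr\Big)^q .
\]
It remains to sum over $i$.
\end{proof}

For divergence-free $b$, define the trilinear form
\[
\T(b,a,a')=-\big\langle P_N(b\cdot\nabla a)-b\cdot\nabla P_Na,\ P_Na'\big\rangle .
\]
Then $\T(b,a,a)=-\langle P_N(b\cdot\nabla a),P_Na\rangle$ is the flux of energy into frequency $N$.

\begin{lemma}\label{commutator}
Let $\tilde P$ be $P_\lambda$ or $P_{\le\lambda}$. There is a probability measure $\mu$ on $\R^3$, depending only on $N$ and $\tilde P$, such that, with $\mathcal I(a,b)^2=\int\big\|\,|a|\,|\tau_yb|\,\big\|^2\mu(dy)$,
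\begin{align}
|\T(\tilde Pb,a,a')|&\le C(\lambda\wedge N)\,\mathcal I(a,b)\,\|P_Na'\|,\label{T1}\\
|\T(P_\lambda b,a,a')|+|\T(P_\lambda b,a',a)|&\le C\lambda N\,\mathcal I(a,b)\,\|a'\|_{H^{-1}},\label{T2}\\
|\T(P_\lambda b,a,a)|&\le C(\lambda\wedge N)^{5/2}N^{-2\alpha}\|P_\lambda b\|\,\|a\|_{H^\alpha}^2 .\label{T3}
\end{align}
In the last two lines $\tilde P=P_\lambda$.
\end{lemma}

\begin{proof}
Let $\varphi$ and $\tilde\varphi$ be the convolution kernels of $P_N$ and $\tilde P$. Then
\[
P_N(\tilde Pb\cdot\nabla a)-\tilde Pb\cdot\nabla P_Na=\iint\big(\tilde\varphi(z-y)-\tilde\varphi(z)\big)\big(\nabla\varphi(y)\cdot\tau_zb\big)\,\tau_ya\,dy\,dz .
\]
The kernel in $(y,z)$ has $L^1$ norm at most $C\int|\nabla\varphi(y)|\min(1,\lambda|y|)\,dy\le C(\lambda\wedge N)$. Minkowski's and Jensen's inequalities give \eqref{T1}, for a measure $\mu_1$.

We can also pair $\tau_zb$ with the last argument, and write $P_Na=\int\varphi(y')\tau_{y'}a\,dy'$. This gives
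\[
|\T(\tilde Pb,a',a)|\le C(\lambda\wedge N)\,\mathcal I(a,b)\,\|a'\|
\]
for a measure $\mu_2$. We take $\mu=(\mu_1+\mu_2)/2$. In the last estimate, $a'$ may be replaced by $P_{\le4(\lambda\vee N)}a'$ without changing the left side. Together with \eqref{T1}, this proves \eqref{T2}.

For \eqref{T3}, suppose first that $\lambda\le N/8$. Only frequencies $|\xi|\ge N/4$ of the middle argument contribute. The commutator has norm at most $C\|\nabla P_\lambda b\|_{L^\infty}\le C\lambda^{5/2}\|P_\lambda b\|$ on $L^2$, and the claim follows. If $\lambda>N/8$, write
\[
\T(P_\lambda b,a,a)=-\langle P_\lambda b\cdot\nabla P_{\le N}a,P_N^2a\rangle+\langle(1-P_{\le N})a,P_\lambda b\cdot\nabla P_N^2a\rangle .
\]
Bernstein's inequality bounds both gradients in $L^\infty$ by $CN^{5/2-\alpha}\|a\|_{H^\alpha}$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{apriori}}

By symmetry it is enough to consider $v^+$. We repeatedly use $\|P_Nv\|\le CN^{-\alpha}$ and $\kappa\ge\alpha-\frac18$.

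\emph{Step 1: Reduction to the flux.} For $0<t<\zeta$,
\[
\frac12\frac d{dt}\|P_Nv^+\|^2+\frac{\nu_0}4N^2\|P_Nv^+\|^2\le\Phi+\Psi+CN^{-2},
\]
where
\[
\Phi(t)=\T(\tau_{B_t}v^-,v^+,v^+),\qquad\Psi(t)=\nu_1\one_{\{t<\zeta\}}\langle\Delta\tau_{B_t}P_Nv^-,P_Nv^+\rangle .
\]
We integrate with the weight $e^{-\nu_0N^2(t-r)/2}$, apply the second mean value theorem on each $S_i$ and sum a geometric series. This yields
\[
E\sup_{t\le\zeta}\|P_Nv^+\|^2\le CN^{-2}+C\N(\Phi)+C\N(\Psi).
\]

\emph{Step 2: The term $\Psi$.} For $t\in S_i$ with $t\le\zeta$, the multiplier $\int_{t_{i-1}}^t\Delta\tau_{B_r}dr$ is bounded by $CN^{-1/4}$ on the frequencies of $P_N$, because $\Gamma(\zeta)\le A$. Integration by parts in time and \eqref{timeder} give
\[
\Big|\int_{t_{i-1}}^t\Psi\,dr\Big|\le CN^{-1/4}\Big(N^{-2\alpha}+N^{1-\alpha}\int_{S_i}K^{1/2}dr\Big).
\]
By \eqref{Nbounds} and Lemma~\ref{windows},
\[
\N(\Psi)\le CN^{-1/4}(N^{-2\alpha}+N^{-\alpha-\kappa})\le CN^{-2\alpha-1/8}.
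\]

\emph{Step 3: Low frequencies of the drift.} Choose $J$ with $N^{6/7}\le J<2N^{6/7}$. Decompose $\Phi(t)=\Phi_{\le J}(t)+\sum_{\lambda>J}\Phi_\lambda(t,t)$, where $\Phi_{\le J}$ has $P_{\le J}v^-$ in place of $v^-$, and
\[
\Phi_\lambda(r,t)=\T\big(P_\lambda\tau_{B_t}v^-(r),v^+(r),v^+(r)\big).
\]
With these arguments, the quantity $\mathcal I^2$ of Lemma~\ref{commutator} is $\bar I(r,t)=\int I_y(r,t)\,\mu(dy)$. Since $\mu$ is deterministic, Minkowski's inequality shows that $\bar I$ also satisfies the bound of Lemma~\ref{windows}. By \eqref{T1} and \eqref{Nbounds},
\[
\N(\Phi_{\le J})\le CJN^{-\alpha-1-\kappa}\le CN^{-2\alpha-1/56}.
\]

\emph{Step 4: Freezing the fields.} For $\lambda>J$ we have $\delta_\lambda\le N^{-15/7}\le N^{-2}$. Write
\[
\Phi_\lambda(t,t)=Y_\lambda(t)+E_\lambda(t),\qquad Y_\lambda(t)=\Phi_\lambda(t-\delta_\lambda,t),\qquad E_\lambda(t)=\int_0^{\delta_\lambda}(\partial_r\Phi_\lambda)(t-\rho,t)\,d\rho .
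\]
We use \eqref{T2} when the derivative falls on $v^+$, and \eqref{T3} when it falls on $v^-$. With \eqref{timeder},
\[
|\partial_r\Phi_\lambda(r,t)|\le C\lambda N\big(K(r)+\bar I(r,t)\big)+C\lambda(\lambda\wedge N)^{5/2}N^{-2\alpha}K(r)^{1/2}.
\]
Therefore, by \eqref{Nbounds} and Lemma~\ref{windows},
\begin{align*}
\sum_{\lambda>J}\N(E_\lambda)&\le C\sum_{\lambda>J}\lambda^{-3/2-\theta}\big(N^{1-2\kappa}+(\lambda\wedge N)^{5/2}N^{-2\alpha-1}\big)\\
&\le CN^{-2/7-2\kappa}+CN^{-2\alpha-\theta}\le CN^{-2\alpha-1/28}+CN^{-2\alpha-\theta}.
\end{align*}

\emph{Step 5: The frozen terms.} Let $\bar Y_\lambda(t)=E[Y_\lambda(t)\mid\F_{t-\delta_\lambda}]$ for $t\ge\delta_\lambda$, and $\bar Y_\lambda=Y_\lambda$ for $t<\delta_\lambda$. In the first case, \eqref{smooth} and \eqref{T3} give
\[
|\bar Y_\lambda|\le C\lambda^{5/2}e^{-\lambda^2\ell(\delta_\lambda)^2/8}\le C\lambda^{-10}.
\]
In the second case the fields are the smooth initial data, and \eqref{T1} gives $|\bar Y_\lambda|\le C$. Hence
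\[
\sum_{\lambda>J}\N(\bar Y_\lambda)\le C\sum_{\lambda>J}(\lambda^{-10}+\delta_\lambda)\le CN^{-2}.
\]
The difference $Y_\lambda-\bar Y_\lambda$ satisfies the hypothesis of Lemma~\ref{martingale} with $\delta=\delta_\lambda$. By \eqref{T1}, its square is at most $C\lambda^2N^{-2\alpha}\bar I(t-\delta_\lambda,t)+C\lambda^{-20}$. Thus
\[
\sum_{\lambda>J}\N(Y_\lambda-\bar Y_\lambda)\le C\sum_{\lambda>J}\big(\lambda^{-1/4}N^{-\alpha-\kappa}+\lambda^{-10}\big)\le CN^{-2\alpha-5/56}.
\]
Adding the bounds of Steps 1--5 proves Theorem~\ref{apriori}.\qed

\subsection{Existence of global regular solutions}

\begin{proof}[Proof of Theorem~\ref{main}]
We return to the unstopped solution. Let $M_\alpha=\sup_{t<T\wedge T^*}\|v(t)\|_{H^\alpha}$. By Lemma~\ref{local}, $M_0<\infty$.

Suppose that $M_\alpha<\infty$ almost surely for some $\alpha\le1/2$. Summing Theorem~\ref{apriori} over $N$ gives
\[
E\sup_{t\le\zeta}\|v(t)\|_{H^{\alpha+\varepsilon/3}}^2\le C,
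\]
uniformly in $R$. On the event $\{M_\alpha\le A,\ \Gamma(T)\le A\}$, the times $\zeta$ increase to $T\wedge T^*$ as $R\to\infty$. By monotone convergence, $M_{\alpha+\varepsilon/3}<\infty$ almost surely on this event. Letting $A\to\infty$, the same holds on almost all of the probability space.

Since $\varepsilon$ does not depend on $\alpha$, finitely many steps give $M_\alpha<\infty$ almost surely for some $\alpha>1/2$. Corollary~\ref{parabolic}(ii) then shows that $T^*>T$ almost surely, and $T$ was arbitrary.
\end{proof}

\section{The Brownian case}

In this section $H=1/2$ and $\nu=\eta>0$, so that $\nu_1=0$. We write $\|v\|_\infty=\max_\pm\|v^\pm\|_{L^\infty}$. The usual energy estimate
\[
\tfrac d{dt}\|v\|_{H^3}^2\le C(1+\|v\|_\infty^2)\|v\|_{H^3}^2+C\|f\|_{H^3}^2
\]
shows that $\|v\|_\infty$ is unbounded on $[0,T^*)$ if $T^*<\infty$. The idea is that, at every scale, the noise has the same positive chance of suppressing the interaction for longer than a Type I singularity can wait.

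\subsection{A deterministic averaging lemma}

Let $w$ be a continuous $1$-periodic path with $w(0)=0$ whose occupation measure over a period is Lebesgue measure on $[0,1]^3$. A Peano curve, run forwards and then backwards, has this property. Put $w_n(t)=nw(nt)$.

\begin{lemma}\label{averaging}
For every $M>0$ there is an integer $n$ with the following property. Let $v$ be a smooth solution of \eqref{rE}, on $\R^3$ or on a torus of any size, such that
\[
\|v(0)\|_\infty\le1,\qquad\sup_{t\le M}\|f^\pm(t)\|_{L^\infty}\le\frac1n,\qquad\sup_{t\le M}|B_t-B_0-w_n(t)|<\frac1n .
\]
Then $\|v(t)\|_\infty<2$ for all $t\le M$ with $t<T^*$.
\end{lemma}

\begin{proof}
After translating $v^-$, we may assume $B_0=0$. Suppose that for each $n$ there is a solution $v_n$, with path $B^n$, whose norm first reaches $2$ at a time $t_n\le M$. We regard it as a function on $\R^3$. After passing to a subsequence and translating, we may assume $t_n\to\bar t$ and $|v_n^+(t_n,0)|\to2$. The case of $v_n^-$ is symmetric.

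The kernel of $e^{\nu t\Delta}\Pi\diverg$ has $L^1$ norm $Ct^{-1/2}$, and its gradient has $L^1$ norm $Ct^{-1}$. The mild formulation therefore gives
\[
\|v_n(t)\|_\infty\le1+C\sqrt t+t/n\qquad(t\le t_n),
\]
so $\bar t>0$. It also shows that, for each $s>0$, the $v_n$ are H\"older continuous on $[s,t_n]\times\R^3$, uniformly in $n$; see \cite[Section~3]{KNSS}. Extend them as constants in time after $t_n$. Along a subsequence, $v_n^+\to a$ locally uniformly on $(0,\bar t\,]\times\R^3$, and $\tau_{B^n}v_n^-\to b$ weakly-$*$ in $L^\infty$. In particular $|a(\bar t,0)|=2$.

We claim that $b$ does not depend on $x$. For $0<s<t<\bar t$ and $y\in\R^3$, consider
\[
\int_s^t\big(v_n^-(r,x+y-B^n_r)-v_n^-(r,x-B^n_r)\big)\,dr .
\]
By equicontinuity, we make an error $o(1)$ if we replace $B^n$ by $w_n$ and freeze the time variable of $v_n^-$ on each period. Each full period then gives $1/n$ times the difference of two averages over cubes of side $n$, shifted by $y$. This difference is at most $C|y|/n$. The two incomplete periods give $O(1/n)$. So the integral tends to zero uniformly in $x$, which proves the claim.

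We can pass to the limit in the mild formulation, started at any time $s>0$. Since $b=b(t)$ and $\diverg a=0$, the pressure term vanishes, and $a$ is a bounded solution of $\partial_ta+b(t)\cdot\nabla a=\nu\Delta a$. Hence
\[
2\le\|a(\bar t\,)\|_{L^\infty}\le\|a(s)\|_{L^\infty}\le1+C\sqrt s ,
\]
which is false for small $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{typeI}}

It is enough to show that, for every integer $M$, the event
\[
\Omega_M=\big\{T^*\le M\ \text{ and }\ (T^*-t)\|v(t)\|_\infty^2\le M\ \text{ for all }t<T^*\big\}
\]
has probability zero. Take $n$ from Lemma~\ref{averaging}. Wiener measure has full support, so
\[
c=P\Big(\sup_{t\le M}|B_t-w_n(t)|<1/n\Big)>0 .
\]
Let $T_k=M\wedge\inf\{t:\|v(t)\|_\infty\ge k\}$. These stopping times increase to $T^*\wedge M$, and $\Omega_M$ belongs to the $\sigma$-field generated by the $\F_{T_k}$.

For large $k$, on $\Omega_M$ we have $T_k<T^*$, $\|v(T_k)\|_\infty=k$ and $T^*-T_k\le M/k^2$. The rescaled field $k^{-1}v(T_k+t/k^2,x/k)$ solves \eqref{rE} with a force of size $O(k^{-3})$ and with the path $kB_{T_k+t/k^2}$. The increments of this path have the law of $B$ and are independent of $\F_{T_k}$.

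If these increments stay within $1/n$ of $w_n$ on $[0,M]$, Lemma~\ref{averaging} bounds $\|v\|_\infty$ by $2k$ on $[T_k,T^*)$. This cannot happen on $\Omega_M$. Hence $P(\Omega_M\mid\F_{T_k})\le1-c$ for all large $k$. By L\'evy's zero--one law, these conditional probabilities converge almost surely to $\one_{\Omega_M}$. Therefore $P(\Omega_M)=0$.\qed

\end{document}
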